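\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\V}{\overline V}
\newcommand{\kk}{\langle\kappa\rangle}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\defn}{\medskip\noindent{\bf Definition.} }
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim #1.} }

\title{Free Kleinian Groups Whose Limit Set Is The Whole Sphere, With An Application To Ergodicity.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge4$ we construct a finitely generated, free, discrete group of isometries of hyperbolic $n$-space whose limit set is the whole sphere at infinity. The action on the sphere has a wandering set of positive measure. Thus the ergodicity theorem for finitely generated Kleinian groups fails in every dimension above three, as Kapovich expected. The groups are obtained by gluing pairs of cusps of a finite cover of a degenerate $3$-manifold. The main tool is a combination theorem in which thickenings may bump along a single chain of spheres, which can be steered.
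\end{abstract}

\section{Introduction}

A finitely generated discrete group of isometries of $\HH^3$ whose limit set is the whole sphere acts ergodically on that sphere. Canary \cite{Can} proved this for tame groups, and tameness is due to Agol \cite{Ag} and Calegari--Gabai \cite{CG}. Kapovich \cite[Theorem 10.13]{Kap} gives a counterexample to the corresponding statement in the complex hyperbolic plane. He remarks that it probably also fails in real hyperbolic spaces of higher dimension, but that an example would be difficult to construct. We construct one in each dimension, and the group is free.

\begin{theorem}[free groups of the first kind]\label{main}
For every $n\ge4$ there is a finitely generated, free, discrete group $K<Isom^+(\HH^n)$ such that:\\
(a) The limit set of $K$ is $S^{n-1}$.\\
(b) There is a compact set $E\subset S^{n-1}$ of positive Lebesgue measure whose $K$-translates are pairwise disjoint.
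\end{theorem}

Disjoint subsets of $E$ have disjoint orbits. So the action on $S^{n-1}$ is minimal and not ergodic, and the bounded harmonic functions on $\HH^n/K$ form a space of infinite dimension.

Part (a) appears to be new on its own. In dimensions above three the published examples we know of finitely generated groups with infinite covolume and full limit set come from kernels of homomorphisms of lattices onto $\Z$, see \cite{JNW}, \cite{Ki}, \cite{IMM}. These act ergodically by \cite{LS}. In the other direction Bowen \cite{Bow} showed that, for even $n\ge4$, limit sets of free convex cocompact groups have Hausdorff dimension bounded away from $n-1$. Our groups have large rank and contain parabolics. We do not obtain purely loxodromic examples.

The method comes from the convex combination theorem of Baker and Cooper \cite{BC}. They glue convex manifolds, in particular along cusps, and obtain a discrete group provided certain thickenings do not bump. They remove bumping by passing to finite covers. We glue pairs of cusps of a finite cover of a $3$-manifold, inside $\HH^n$, so that two copies of $\HH^3$ meeting at a cusp are parallel. The cover removes the bumping {\em except along one infinite chain of arcs}. Their theorem therefore does not apply, and we prove a replacement.

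At infinity the chain is a string of tangent $2$-spheres. Its shape depends on which cusps the arcs visit, and this is controlled by the residues of a sequence of Dehn filling coefficients. The coefficients can be changed far out in the end of the $3$-manifold while hardly moving the generators. In this way the string can be sent along a thin tube to any given open set. We do this for each set of a countable base and pass to a limit. The tubes are so thin that they miss a set of positive measure.

Section 2 describes the $3$-manifolds and section 3 shows how to steer a chain. In section 4 we glue the cusps. In section 5 we find a route to a given open set. Section 6 contains the {\em chain combination theorem} (\ref{comb}), and (\ref{main}) is deduced in section 7.

Several other ideas are borrowed. Degenerate ends made by repeated Dehn filling go back to Thurston \cite{Th2} and Bonahon--Otal \cite{BO}. The local estimates are a ping-pong argument of Klein--Maskit type \cite{Mas}. Strings of spheres in $S^3$ were used to build Kleinian groups in \cite{GLT}. Locating a wandering set outside the isometric spheres is classical, see \cite{Su}. For other failures of three-dimensional theorems in higher dimensions see \cite{KP} and \cite{Du}.

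\section{A Sequence Of Punctured Torus Groups.}

Fix $n\ge4$. Put $V=\C\times\R^{n-3}$ and $\V=V\times[0,\infty)$, so $\HH^n$ is the interior of $\V$. We write $\C$ for the plane $\C\times\{0\}$ in $V$, and fix a unit vector $\nu\in\R^{n-3}$. Distances are Euclidean unless stated otherwise, and $B(\rho)$ is the closed ball in $\V$ of radius $\rho$ about $0$. The {\em level} $\lev(y)$ is the imaginary part of the $\C$-coordinate of $y$. Let $\iota(y)=y/|y|^2$.

A M\"obius map $g$ that moves $\infty$ has the form $g(y)=a+rO\iota(y-b)$ with $O$ orthogonal. We write $a=a(g)$, call $b=b(g)$ the {\em pole}, and call $r=r(g)$ the {\em size}. Thus
\begin{equation}\label{offset}
|g(y)-a(g)|=\frac{r(g)}{|y-b(g)|},\qquad |g'(y)|=\frac{r(g)}{|y-b(g)|^2}.
\end{equation}
The image of the horoball of points of height at least $h$ has diameter $r(g)/h$. The group $PSL_2(\C)$ acts on $\V\cup\{\infty\}$ by Poincar\'e extension.

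Let $\Sigma$ be a punctured torus. Let $\mathfrak c_j$, for $j\ge0$, be alternately one and the other of two simple closed curves that meet once. Define
$$N_0=\Sigma\times[0,\infty)\ \setminus\ \bigcup_j\mathfrak c_j\times\{j\}.$$
Take the basepoint on a vertical line near the puncture. Let $\kappa$ be the loop round the puncture, and $g_j$ the standard generator parallel to $\mathfrak c_j$ in $\Sigma\times\{j\}$. The $g_j$ generate $\pi_1N_0$ and form a basis of $H_1(N_0)$.

The block between $j$ and $j+1$ is a regular ideal octahedron with four alternate faces glued in pairs. The poles of the octahedron correspond to $\mathfrak c_j$ and $\mathfrak c_{j+1}$, and the equatorial vertices to the puncture. The other four faces form two totally geodesic thrice-punctured spheres. The equatorial edges give two arcs from the puncture to itself, which represent $g_j$ and $g_{j+1}$. Hence $N_0$ is hyperbolic with geodesic boundary.

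Put the puncture at $\infty$, so that the octahedra at $\infty$ lie over unit squares. Each block contributes a ring of four squares. So we may assume that $\kappa(z)=z+4$ and that $a(g_j)$ and $b(g_j)$ have level $j$. In the standard horoball packing of the octahedral tessellation, the horoballs joined to $\infty$ by an edge have diameter $1$, and all the others have diameter at most $1/2$. Therefore $r(g_j)=1$, and elements outside $\kk$ and the double cosets $\kk g_j^{\pm1}\kk$ have size at most $1/2$.

Set $\gamma_k=g_{4k}$. Shifting by four blocks is conjugation by a translation. So there are $\omega\in\C$ of level $4$, and a reflection $A$ in a real hyperplane containing the directions orthogonal to $\C$, such that for all $k$
\begin{equation}\label{model}
a(\gamma_{k+1})-b(\gamma_k)=\omega,\qquad \gamma_k(b(\gamma_k)+y)=a(\gamma_k)+R(y),\quad R=A\iota .
\end{equation}

Given integers $f_1,\dots,f_s$, let $N_s$ be obtained by filling each $\mathfrak c_j$, $1\le j\le s$, along the slope $[g_{j+1}]-[g_{j-1}]-f_j[g_j]$. Such a filling amounts to regluing by a power of a Dehn twist. So the part of $N_s$ below $s+1$ is again a product with two boundary curves removed. Its fundamental group is the free group $F=\langle g_0,g_1\rangle$, and it contains $g_0,\dots,g_{s+1}$.

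\defn $N_s$ is {\em admissible} if it is complete hyperbolic with geodesic boundary, and its holonomy group $\Gamma_s$ satisfies the following.\\
(A1) The stabilizer of $\infty$ is generated by $\kappa(z)=z+4$, and finite limit points have level greater than $-1$.\\
(A2) The part above $s+1$ is isometric to that part of $N_0$. The $g_j$ with $j\ge s+1$ are those of $\Gamma_0$, conjugated by one translation.\\
(A3) $r(g_j)<1.01$ for all $j$. There is $\theta<0.6$ bounding the size of every element outside $\kk$ and the double cosets $\kk g_j^{\pm1}\kk$.\\
(A4) The levels of $a(g_j)$ and $b(g_j)$ differ from $j$ by less than $0.01$, and $|a(\gamma_{k+1})-b(\gamma_k)-\omega|<0.01$.

\medskip
In this case $F$ injects into $\Gamma_s$. Since horoballs are disjoint, for any $\eta>0$ and $L$ only finitely many double cosets have $r(g)\ge\eta$ and $\lev a(g)\le L$.

\begin{lemma}[filling one more cusp]\label{fill}
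If $N_s$ is admissible then so is $N_{s+1}$ when $|f_{s+1}|$ is large. As $|f_{s+1}|\to\infty$ the natural homomorphisms $\Gamma_s\to\Gamma_{s+1}\subset PSL_2(\C)$ converge to the inclusion. Given $\eta>0$ and $L$, there are finitely many double cosets of $\Gamma_s$ whose images, for all large $|f_{s+1}|$, contain every $g\in\Gamma_{s+1}\setminus\kk$ with $r(g)\ge\eta$ and $\lev a(g)\le L$.
\end{lemma}

\begin{proof}
We use Thurston's Dehn filling theorem \cite{Th1}, \cite[Chapter E]{BP}. If cusps of a finite volume hyperbolic $3$-manifold are filled along slopes tending to infinity, then the results are eventually hyperbolic, they converge geometrically to the original, and the holonomies converge.

Apply this to the double of the part of $N_s$ below $s+2$, filling $\mathfrak c_{s+1}$ and its mirror image symmetrically. By Mostow rigidity each half has geodesic boundary. The boundary consists of thrice-punctured spheres, which are rigid, so the blocks above $s+2$ can be glued back unchanged. Hence $N_{s+1}$ is hyperbolic and converges geometrically to $N_s$, with converging holonomy. This gives (A1), (A2), (A4) and the bound on $r(g_j)$, because only finitely many strict inequalities are involved.

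A double coset corresponds to a geodesic arc from the puncture to itself, and the length between its initial and terminal horospheres of height $1$ is $-\log r(g)$. By geometric convergence, the arcs of bounded length that start in a fixed compact part of the cusp annulus eventually come from finitely many arcs of $N_s$. This is the last assertion. An arc of size at least $1/2$ starting at a high enough level stays in the unchanged blocks. Together these two facts give the rest of (A3).
\end{proof}

\section{Steering A Chain Of Spheres.}

A {\em program} is a sequence $d_0,d_1,\dots$ of vectors in $V$. Put
$$S_k(y)=R(y+d_k),\qquad Q_{j,k}=S_{j+1}\cdots S_k,\qquad \nu_k=(-1)^k\nu .$$
Consider M\"obius maps $\Phi_k$ with $\Phi_k=\Phi_{k-1}S_k$. The spheres $\Phi_k(\C\cup\infty)$ form a string in which neighbors are tangent. Write
$$\Phi_k(y)=q_k+\ell_kO_k\iota(y-p_k),\qquad U_k=-\ell_kO_k\nu_k,\qquad e_k=-\ell_kO_k\iota(p_k).$$
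Let $\rho_x$ be the reflection in $x^\perp$. From the identity $\iota(\iota y-\iota x)=-x+|x|^2\rho_x\iota(y-x)$ we get
$$p_{k+1}=R(p_k)-d_{k+1},\quad q_{k+1}=q_k+e_k,\quad \ell_{k+1}=\ell_k/|p_k|^2,\quad O_{k+1}=O_k\rho_{p_k}A,$$
and hence
\begin{equation}\label{U}
U_{k+1}=\frac{2\langle e_k,U_k\rangle e_k-|e_k|^2U_k}{|U_k|^2}.
\end{equation}
Thus $q_k,\ell_k,O_k$ depend only on $\Phi_{k-1}$, and the choice of $d_k$ sets $p_k$.

Fix $0<\beta\le0.01$ so small that the first $1000$ iterates of $x\mapsto1/(2-\beta-x)$, starting at $0.96$, stay below $1.04$. This is possible because for $\beta=0$ the map preserves $[0,1]$.

\begin{lemma}[steering]\label{steer}
There are $b\in(0,\beta]$, $\epsilon\in(0,10^{-3}]$ and a finite set $D$ of vectors within $\beta$ of $\pm2\nu$ with the following property. Suppose $k$ is even, $|p_{k-1}-\nu_{k-1}|\le b$, and $c$ is a curve in $V$ with $|c'(t)-c'(k)|\le\epsilon|c'(k)|$ on $[k,k+2]$. Suppose
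\begin{equation}\label{track}
|q_k-c(k)|\le\epsilon|c'(k)|,\qquad |U_k-c'(k)|\le\epsilon|c'(k)|.
\end{equation}
Then there are $d_k,d_{k+1}\in D$ such that $|p_j-\nu_j|\le b$ for $j=k,k+1$, and equation~\eqref{track} holds for $k+2$.
\end{lemma}

\begin{proof}
Choose $b$ so that $R(p)-p'$ is within $\beta$ of $2\nu_{j-1}$ whenever $p$ and $p'$ are within $b$ of $\nu_{j-1}$ and $\nu_j$. Normalize by a similarity so that $q_k=0$, $\ell_k=1$ and $O_k=I$. Then $(q_{k+2},U_{k+2})$ is a fixed smooth function of $(p_k,p_{k+1})$, with value $(2U_k,U_k)$ at $(\nu_k,\nu_{k+1})$.

Near this point $(e_k,e_{k+1})=(U_k+\xi_1,U_k+\xi_2)$ are local coordinates. By equation~\eqref{U} the derivative of the function is $(\xi_1,\xi_2)\mapsto(\xi_1+\xi_2,\,2\xi_2-2\xi_1)$, which is invertible. So there is $\epsilon$ such that every pair whose entries are within $10\epsilon$ of $2U_k$ and $U_k$ is attained with $|p_j-\nu_j|\le b/2$. The hypotheses imply that $(c(k+2),c'(k+2))$ is such a pair.

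Choose $\eta\le b/2$ so that moving $p_k$ and $p_{k+1}$ by $\eta$ changes the value by less than $\epsilon/2$. Let $D$ be $\eta$-dense in the two balls of radius $\beta$ about $\pm2\nu$. Then $d_k$ and $d_{k+1}$ can be chosen in turn to put $p_k$ and $p_{k+1}$ within $\eta$ of the desired points.
\end{proof}

From now on programs take values in $D$.

\defn A {\em track} is a smooth embedded compact arc $\alpha\subset V$, with a smooth parametrization $c$ of a subarc by a ray $[t_0,\infty)$, such that
$$-\epsilon/10\le(\log|c'|)'\le0$$
and $c(t)$ converges to an interior point $z$ of $\alpha$. We call $z$ the {\em apex}. The closed subarc $\sigma$ beyond $z$ is the {\em lead}. A program {\em follows} the track from $k_1$ on if there are maps $\Phi_k$ as above such that, for $k\ge k_1$, we have $|p_k-\nu_k|\le b$, with equation~\eqref{track} holding for even $k$.

\medskip
The arc $\alpha$ has bounded curvature, and every chord is at least the smaller of half the arclength and a positive constant. Also the arclength from $c(t)$ to $c(t+1000)$ is at least $600|c'(t)|$. So there is a speed $s(\alpha)>0$ such that, once $|c'(t)|\le s(\alpha)$, the hypothesis on $c'$ in (\ref{steer}) holds and
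\begin{equation}\label{room}
|\xi-c(t)|\ge200|c'(t)|\quad\mbox{for all }\xi\in\alpha\mbox{ beyond }c(t+1000).
\end{equation}
In particular, by (\ref{steer}), a track whose speed is at most $s(\alpha)$ is followed by some program from $0$ on.

\begin{lemma}[no bumping along the chain]\label{chain}
Suppose a program follows a track from an even index $k_1$ on, and $|c'(k_1)|\le s(\alpha)$. Then for $k_1\le j\le k$:\\
(a) $\Phi_k(B(0.96))$ lies within $71|c'(k)|$ of $c(k)$.\\
(b) $Q_{j,k}(B(0.96))$ and $\Phi_j^{-1}(\sigma)$ lie in the interior of $B(1.05)$.
\end{lemma}

\begin{proof}
Equation~\eqref{track} and the recursion give $\ell_k\le2|c'(k)|$ and $|q_k-c(k)|\le3|c'(k)|$, for odd $k$ as well as even. Since $0.99\le|p_k|\le1.01$, equation~\eqref{offset} gives (a). It also shows that $\Phi_j$ maps the complement of the interior of $B(1.05)$ to within $53|c'(j)|$ of $c(j)$. By equation~\eqref{room}, this proves (b) for the lead and for $k\ge j+1000$. For smaller $k$ use $|S_i(y)|\le1/(2-\beta-|y|)$ and the choice of $\beta$.
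\end{proof}

\begin{lemma}[redirecting]\label{redirect}
Suppose a program eventually follows a track $\alpha$ with apex $z$. Let $\alpha'$ be a smooth embedded arc extending $\alpha$, let $\sigma'$ be its part beyond $z$, and let $z'$ be an interior point of $\sigma'$. There is $k_1$ such that, for every large even $M$, some program agrees with the given one below $M$ and follows a track on $\alpha'$ with apex $z'$. It has the same maps $\Phi_k$ for $k<M$, and satisfies (\ref{chain}) from $k_1$ on. Every neighborhood of $\sigma'$ contains the sets $\Phi_k(B(0.96))$ with $k\ge M_0$, for some $M_0$ and all $M\ge M_0$.
\end{lemma}

\begin{proof}
Choose $k_1$ with $|c'(k_1)|\le s(\alpha')$. Keep the parametrization up to time $M$. After that let the speed decay more slowly, so that the total length brings the curve to $z'$. Continue the program by (\ref{steer}). The last assertion follows from (\ref{chain})(a).
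\end{proof}

\section{Gluing Cusps In A Finite Cover.}

Choose positive integers $x_d$ and $\bar x_d$, for $d\in D$, so that in some order each is more than twice the one before. Let $m$ be a prime more than twice the largest. Regard these integers as points on the first axis of $X=(\Z/m)^2$, and call them {\em special}. A nonzero element of $X$ is a difference of two special points in at most one way. Let $x\mapsto\bar x$ interchange $x_d$ and $\bar x_d$. The point $0$ is not special.

Given a program, put $\Delta_k=x_{d_{k+1}}-\bar x_{d_k}\in(\Z/m)^*$ and
$$\lambda_{4k}=(\Delta_k,0),\qquad \lambda_{4k+1}=(0,\Delta_k^{-1}),\qquad \lambda_{4k+2}=(\Delta_k,1),$$
$$\lambda_{4k+3}=(\Delta_k\Delta_{k+1}^{-1}-1,\ \Delta_{k+1}^{-1}).$$
Then $\det(\lambda_j,\lambda_{j+1})=(-1)^j$. So $\lambda_{j+1}=\lambda_{j-1}+f_j\lambda_j$ for exactly one residue $f_j$ modulo $m$. If the filling coefficients $f_1,\dots,f_s$ have these residues, then $g_j\mapsto\lambda_j$ defines a homomorphism $\phi:\Gamma_s\to X$. It is onto on $F$ and kills $\kappa$. In the corresponding cover the puncture has one lift for each $x\in X$. A lift of the arc $g$ joins $x$ to $x+\phi(g)$.

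\defn A {\em system} $\cS$ consists of an admissible $N_s$, a program whose residues agree with $f_1,\dots,f_s$, and a track which the program eventually follows, with its maps $\Phi_k$.

\medskip
For each $x\in X$ take a copy $\V_x$ of $\V$, called a {\em picture}. It is $\HH^n$ seen from the cusp $x$. An {\em arc} is an element $g\in\Gamma_s\setminus\kk$ regarded as a map from $\V_{x+\phi(g)}$ to $\V_x$. A {\em hop} is the translation by $d-\omega$ from $\V_{\bar x_d}$ to $\V_{x_d}$, or its inverse. We write $T$ for any hop. It commutes with $\kappa$, changes levels by less than $5$, and moves $\C$ to a parallel plane at distance at least $1.99$. This is the gluing of the cusp $\bar x$ to the cusp $x$.

A {\em word at $x$} is a composition $h_1Th_2\cdots Th_l$ of arcs and hops which ends up in $\V_x$, with $l\ge1$. The $h_i$ are its {\em letters}. We do not distinguish words that differ by moving powers of $\kappa$ across hops.

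The powers of $\kappa$ and the words from $\V_0$ to itself make up a group $G$. They are the normal forms in the HNN extension of $\ker\phi$ that identifies the cusp groups at $x$ and $\bar x$. Restricting the letters to $F$ gives a subgroup $K$. Abstractly, $K$ is the fundamental group of the surface obtained from a finite cover of a one-holed torus by gluing some, but not all, boundary components in pairs. So $K$ is finitely generated and free. As an abstract group it depends only on $\phi|F$, hence only on $d_0$ and $d_1$.

\medskip
The purpose of the cover is the following. An arc of size more than $0.6$ lies in some $\kk g_j^{\pm1}\kk$. If it joins two special pictures, then $\lambda_j$ is on the first axis, so $j=4k$. By uniqueness of differences the arc is, up to powers of $\kappa$,
$$\gamma_k:\V_{x_{d_{k+1}}}\longrightarrow\V_{\bar x_{d_k}}$$
or its inverse. We call these, and their multiples by powers of $\kappa$, {\em chain arcs}. A {\em link} is a junction $\gamma_{k-1}T\gamma_k$ or its inverse, up to powers of $\kappa$ at the two ends. By (A4), if $g$ and $g'$ are chain arcs and $gTg'$ is not a link, then
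\begin{equation}\label{far}
|Ta(g')-b(g)|\ge3.9 .
\end{equation}
Indeed either the levels differ by nearly a nonzero multiple of $4$, or a power of $\kappa$ intervenes.

For large $k$, equation~\eqref{model} and (A2) give
\begin{equation}\label{exact}
\gamma_{k-1}T(a(\gamma_k)+y)=a(\gamma_{k-1})+S_k(y).
\end{equation}
A {\em syllable} of a word is a maximal string of letters joined by links. Up to powers of $\kappa$ it is a single arc which is not a chain arc, a {\em forward run} $\gamma_jT\cdots T\gamma_k$, or a {\em backward run} $\gamma_k^{-1}T\cdots T\gamma_j^{-1}$, where $j\le k$.

For large $k$ put $\sigma_k=a(\gamma_k)+\Phi_k^{-1}(\sigma)\subset\V_{\bar x_{d_k}}$. Then $\sigma_{k-1}=\gamma_{k-1}T\sigma_k$, and we use this to define $\sigma_k$ for the remaining $k$. Let $\cH$ be the horoball of points of height at least $100$, including $\infty$.

\defn The {\em marked points} of length $0$ are the points of $\C$ in each picture and the points of the sets $\kappa^i\sigma_k$. If $g$ is an arc, and $y$ is in $\cH$ or is the hop of a marked point, then $g(y)$ is a marked point. Its {\em length} is the number of arcs that have been applied, and these arcs spell its {\em address}. We call $y$ its {\em input}, $g$ its {\em first letter}, and $|g(y)-a(g)|$ its {\em offset}. A point of $\sigma_k$ is given the infinite address $\gamma_kT\gamma_{k+1}\cdots$, with input in $T\sigma_{k+1}$.

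Let $Z_x$ be the closure of the set of marked points in $\V_x$. For special $x$ let $Z_x^*=TZ_{\bar x}$. Note that the pole of a word is a marked point.

\defn A system is {\em good} if no marked point is $\infty$ and, for all special $x$:\\
(G1) $\dist(Z_x^*,\C)>0$.\\
(G2) All points of $Z_x$ of sufficiently high level are within $1.05$ of $\C$.\\
(G3) $Z_x\cap Z_x^*=\emptyset$.

\medskip
By (G1) and equation~\eqref{offset}, offsets in a good system are bounded. So $Z_x\cap\{\lev\le L\}$ is the union of a half-plane and a set which is compact modulo $\kappa$. By (G1) and (G3) it has positive distance from $Z_x^*$.

\begin{lemma}[good systems are discrete]\label{finite}
In a good system the sizes of words are bounded, and $G$ is discrete and torsion-free. Given $\eta>0$ and $L$, there are only finitely many words $u$, up to powers of $\kappa$ at the ends, with $r(u)\ge\eta$ and $\lev a(u)\le L$.
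\end{lemma}

\begin{proof}
The horoball $u(\cH)$ consists of marked points, so $u$ moves $\infty$ and $r(u)$ is bounded. Thus a high enough horoball in each picture is precisely invariant under $\kk$. It follows that $G$ is discrete and is a faithful image of the HNN extension. It also follows that the images of this horoball are disjoint, and only finitely many large ones fit in a compact set.
\end{proof}

The next lemma is the local no bumping estimate. Fix $0<\mu\le0.8$ and $L_0$. Call a marked point $y$ in a special picture {\em safe} if $\dist(Ty,\C)\ge\mu$, and if also $\dist(y,\C)\le1.1$ when $\lev y\ge L_0$. Choose $L_1\ge L_0$ so that $\lev a(g)+2/\mu<L_1$ for all arcs with $r(g)\ge0.7\mu$ and $\lev b(g)\le L_0+10$.

\begin{lemma}[bumping happens only at links]\label{local}
Let $l\ge1$. Suppose that, in the special pictures, the marked points of length less than $l$ are safe. Let $y\in\V_x$ and $y'\in\V_{\bar x}$ be marked points of length at most $l$, with $x$ special.\\
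(a) If $\lev y\ge L_1$, then either $\dist(y,\C)\le0.7$, or the first letter of $y$ is a chain arc and its offset is at most $1.14$.\\
(b) If $\lev y\ge L_1+10$, then $|y-Ty'|\ge0.15$, unless $y$ and $y'$ have first letters $g$ and $g'$ such that $g^{-1}Tg'$ is a link.\\
(c) If the first syllable of $y$ is the single chain arc $\gamma_k^{\pm1}$, and $4k\ge L_1+20$, then the offset of $y$ is at most $0.8$.
\end{lemma}

\begin{proof}
(a) Let $g$ be the first letter. If the input is in $\cH$, or if $r(g)<0.7\mu$, then the offset is at most $0.7$. Otherwise $\lev b(g)>L_0+10$, by the choice of $L_1$. The input is the hop of a safe point. So it is at least $1.99-1.1=0.89$ from $\C$, or else its level is less than $L_0+5$. In both cases the offset is at most $r(g)/0.89$. This is less than $0.7$ if $r(g)\le0.6$. Otherwise $g$ is a chain arc and the offset is less than $1.14$.

(b) If $\lev y'<L_1$ the points are far apart. Otherwise (a) applies to both. If one is within $0.7$ of $\C$, the distance is at least $1.99-0.7-1.14$. If both begin with chain arcs, use equation~\eqref{far}.

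(c) The same cases show that the input is at least $1.99-0.7$ from the pole, and $1.01/1.29<0.8$.
\end{proof}

\section{Extending The Track.}

In this section $\cS$ is good. We work in the sphere $\Omega_0=V_0\cup\{\infty\}$ bounding the picture $\V_0$. A {\em sheet} is the image in $\Omega_0$ of $\C\cup\{\infty\}$ under a composition of arcs and hops. Apart from $\C\cup\{\infty\}$ itself, the sheets are the sets $u(T\C\cup\infty)$, where $u$ is a word at $0$ that starts in a special picture. The {\em branch} of $u$ is the closure of the union of the sheets of all words beginning with $u$.

Let $P$ be the closure of the union of all the sheets. It is $G$-invariant, so it contains the limit set of $G$. Using one fixed composition of arcs and hops we regard $\sigma$ as a subset of $\Omega_0$. The other compositions give its $G$-translates.

\begin{lemma}[branches are small]\label{null}
For each $\eta>0$, only finitely many branches, and finitely many translates of $\sigma$, have spherical diameter more than $\eta$. The translates of $\sigma$ are pairwise disjoint, and $\sigma$ meets $P$ only at the apex. The set $P$ is nowhere dense, and $Z_0\cap V\subset P\cup G\sigma$.
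\end{lemma}

\begin{proof}
Lemma (\ref{local}) applies to all marked points, for suitable $\mu$ and $L_0$. By (\ref{local})(b) and (G3) there is $\mu_1>0$ such that, at a junction which is not a link, the input is at least $\mu_1$ from the pole of the preceding word.

Write $u=u_1Tv$, where $v$ is the last syllable and $u_1$ may be absent. The branch of $u$ lies within $r(u_1)/\mu_1$ of $a(u_1)$. By (\ref{finite}) this ball is spherically small for all but finitely many $u_1$. Fix $u_1$. If $g$ is the first letter of $v$, then offsets are at most $r(g)/\mu$. So the branch is small for all but finitely many $g$, counted up to powers of $\kappa$ on the right. A given $g$ begins only finitely many syllables, unless they are forward runs. For a forward run ending at a large index $k$, (\ref{local})(c) puts the branch in a fixed M\"obius image of the closure of $\bigcup_{k'\ge k}\Phi_{k'}(B(0.8))$. These sets shrink to the apex. The same argument applies to translates of $\sigma$, for which $v$ is an infinite forward run.

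For each $k$, the $k$th link divides the sheets into those behind it and those beyond it. By (G3), $\sigma$ misses the closure of the former. The latter shrink to the apex. So $\sigma\cap P=\{z\}$. The double cosets of the $\gamma_k$ are distinct, and $\kk$ is malnormal in $\Gamma_s$. Hence a translate of $\sigma$ by a nontrivial element has an address different from that of $\sigma$. It therefore lies behind some link, and misses $\sigma$ by (G3).

Every sheet contains a limit point of $G$. As the sheets get small, $P$ is the union of the limit set and countably many sheets. Since $P\ne\Omega_0$, the limit set is nowhere dense, and so is $P$ by Baire's theorem. The last assertion follows from the first, together with (\ref{finite}) for the horoballs.
\end{proof}

\begin{lemma}[the quotient is connected]\label{conn}
The manifold $(\Omega_0\setminus P)/G$ is connected.
\end{lemma}

\begin{proof}
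By Borsuk's theorem \cite[Chapter VI]{HW}, two points $y,y'\notin P$ lie in the same component of $\Omega_0\setminus P$ if the inclusion of $P$ in $\Omega_0\setminus\{y,y'\}\simeq S^{n-2}$ is null-homotopic. By (G3) and (\ref{null}), $P$ is the union of a finite tree of tangent sheets and a sequence of arbitrarily small branches. The branches have diameters tending to $0$, and each meets the rest of $P$ in one point. Collapsing them is a retraction close to the identity. So it suffices that the inclusion of each sheet be null-homotopic. This always holds if $n\ge5$.

Suppose $n=4$. Then $y$ and $y'$ are in the same component if no sheet separates them. Say that $y$ {\em faces} a sheet if no other sheet separates $y$ from it. Two points facing a sheet from the same side are in the same component. If $y$ and $y'$ are in different components, then the sheets separating them are nested and finite in number, and $y$ faces the one nearest to it.

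Co-orient $\C$ by $\nu$, and the other sheets by transport. The group $G$ is transitive on sheets and preserves co-orientations. So there are at most two orbits of components, one for each side. In a special picture take a point of very negative level midway between $\C$ and $T\C$. It faces one of these sheets from the positive side and the other from the negative side. Hence there is one orbit.
\end{proof}

\begin{proposition}[a route to any open set]\label{route}
Let $O\subset V_0$ be a nonempty open set. After shortening $\alpha$ at its beginning, there is a smooth embedded extension $\alpha'=\alpha\cup\tau$ which ends in a $G$-translate of $O$ and has the following property. Define $\hat Z_x$ in the same way as $Z_x$, using $\sigma'=\sigma\cup\tau$ in place of $\sigma$. Then the sets $\hat Z_x$ satisfy (G1), (G3), and (G2) with $1.06$ in place of $1.05$. Moreover $\hat Z_0\setminus Z_0$ lies in a countable union of smooth arcs in $V$.
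\end{proposition}

\begin{proof}
By (\ref{null}), $\sigma\setminus\{z\}$ projects to a properly embedded ray in $(\Omega_0\setminus P)/G$. This manifold is connected, has dimension at least $3$, and meets the image of $O$. Prolong the ray smoothly at its endpoint by an embedded arc that ends in the image of $O$, and lift this arc to obtain $\tau$. By general position, $\tau$ avoids the point which is $\infty$ in the space containing the track. Shorten $\alpha$ so that $\alpha\cup\tau$ is embedded.

The arc $\tau$ has positive distance from $P$, which contains the poles of all compositions of arcs and hops starting in $\V_0$. Apply (\ref{finite}) to the inverses of these compositions, and use equation~\eqref{offset}. It follows that in each picture, for each $\eta>0$, only finitely many images of $\tau$ modulo $\kappa$ have Euclidean diameter more than $\eta$.

Thus $\hat Z_x$ is the union of $Z_x$ and some of these images, each attached at its initial point. The images are compact and pairwise disjoint. They miss the sheets, and meet $Z_x\cup Z_x^*$ only at their initial points. The assertions follow.
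\end{proof}

\section{The Chain Combination Theorem.}

Let $\cS$ be good. We consider two kinds of sequence $\cS_1,\cS_2,\dots$ of systems.

\medskip\noindent
{\bf Redirection.} Take $\alpha'$ and $\hat Z_x$ from (\ref{route}). Keep $N_s$, and use the programs of (\ref{redirect}) with $M\to\infty$.

\noindent
{\bf Filling.} Keep the program and the track, and put $\sigma'=\sigma$ and $\hat Z_x=Z_x$. Fill $\mathfrak c_{s+1}$ with $|f_{s+1}|\to\infty$ in the required residue class.

\medskip
In both cases each word of $\cS$ determines a word of $\cS_i$ for large $i$. It has the same pictures and the same links, and converges to the given word. By (\ref{fill}), the arcs of $\cS_i$ with $r(g)\ge\eta$ and $\lev a(g)\le L$ come from finitely many double cosets of arcs of $\cS$. There is also $k_1$, independent of $i$, beyond which equation~\eqref{exact} and (\ref{chain}) hold for $\cS$ and every $\cS_i$.

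\begin{theorem}[chain combination theorem]\label{comb}\ \\
(1) A system on $N_0$ which satisfies (\ref{chain}) from $0$ on is good.\\
(2) Let $\cS$ be good, and let $\cS_i$ be a sequence of either kind. Given $\delta>0$ and $L$, for all large $i$ the system $\cS_i$ is good, and every marked point of $\cS_i$ in $\V_x$ of level at most $L$ is within $\delta$ of $\hat Z_x$.
\end{theorem}

\begin{proof}
We prove (2) and obtain (1) along the way. The argument is an induction on length, with different reasons at low and high levels. At high levels (\ref{local}) confines bumping to the chain, and (\ref{chain}) controls the chain. At low levels a marked point is almost determined by a short initial part of its address, which is a word of $\cS$. The one exception is a long forward run, and that leads to a point near $\sigma'$.

Choose $\mu\le0.8$ with $\dist(\hat Z_x^*,\C)\ge2\mu$. Choose $L_0$ so that, for special $x$, the points of $\hat Z_x$ of level at least $L_0-1$ are within $1.06$ of $\C$. Choose $L_1$ as for (\ref{local}), uniformly for large $i$. Choose $J>k_1$ with $4J\ge L_1+20$. Let $\sigma'_k$ be defined from $\sigma'$ as $\sigma_k$ was from $\sigma$, in the system $\cS$. Finally choose $L_2\ge\max(L,\,4J+2/\mu+20)$ exceeding by $1$ the levels in $\sigma'_0,\dots,\sigma'_J$.

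\claim1 {\em In the picture $\V_x$ containing $\sigma_J$, the set
$$W=\sigma'_J\ \cup\ \bigcup_{k\ge J}\bigl(a(\gamma_J)+Q_{J,k}(B(0.92))\bigr),$$
formed in $\cS$, is compact and disjoint from $\hat Z_x^*$.}

\medskip
It is compact because the balls converge to the apex. The set $\sigma'_J$ misses $\hat Z_x^*$ by (G3). Suppose a point of $\hat Z_x^*$ lay in the $k$th ball. Applying $T\gamma_{k-1}^{-1}\cdots T\gamma_J^{-1}$ would give a point of some $\hat Z_{x'}^*$ within $0.92$ of $a(\gamma_k)\in\C$. At this level the distance to $\C$ is at least $1.99-1.06$. This proves Claim 1.

\medskip
Choose $\mu_1\le0.15$ at most half the distance from $\hat Z_x\cap\{\lev\le L_2+10\}$ to $\hat Z_x^*$, for every special $x$. Decrease $\delta$ so that it is less than $\mu$, $0.04$, $\mu_1/4$ and one third of the distance in Claim 1. We show, for large $i$, that every marked point $y\in\V_x$ of $\cS_i$ satisfies:

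\medskip\noindent
(I) If $\lev y\le L_2$, then $\dist(y,\hat Z_x)<\delta$.\\
(II) If $\lev y>L_2$ and $x$ is special, then $\dist(y,\C)\le1.1$.

\medskip\noindent
A point satisfying (I) and (II) is safe. Points of $\C$ satisfy both. For the lead of $\cS_i$, the $k$th copy has offset less than $1.05$ if $k\ge J$, by (\ref{chain}). For each fixed $k$ it lies arbitrarily near $\sigma'_k$ when $i$ is large. So the points of length $0$ satisfy (I) and (II).

Assume that (I) and (II) hold for lengths less than $l$, so that (\ref{local}) applies. Let $y$ have length $l$. Its offset is at most $1.01/\mu$. How large $i$ must be will not depend on $l$.

\claim2 {\em If the first syllable of $y$ is a run with all indices at least $J$, then the offset of $y$ is less than $1.05$.}

\medskip
Suppose the run is forward, from $j$ to $k<\infty$. By (\ref{local})(c), $y\in a(\gamma_j)+Q_{j,k}(B(0.8))$, and (\ref{chain})(b) applies. For an infinite run use the statement about the lead.

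Suppose the run is $\gamma_k^{-1}T\cdots T\gamma_j^{-1}$. By (\ref{local})(c) the input of $\gamma_j^{-1}$ is $a(\gamma_j)+\xi$ with $|\xi|\ge1.25$. The input of $\gamma_k^{-1}$ is $a(\gamma_k)+Q_{j,k}^{-1}(\xi)$, and $|Q_{j,k}^{-1}(\xi)|>0.96$ by (\ref{chain})(b). So the offset is less than $1/0.96$. This proves Claim 2.

\claim3 {\em The point $y$ satisfies (II). There is a level, independent of $l$, above which $1.1$ may be replaced by $1.05$.}

\medskip
By (\ref{local})(a) we may assume that the first letter is $\gamma_k^{\pm1}$, and $k\ge J$ by the choice of $L_2$. By Claim 2 we may assume that the first syllable is a backward run containing $\gamma_J^{-1}T\gamma_{J-1}^{-1}$. By (I), the input of this $\gamma_J^{-1}$ is within $\delta$ of the set $\hat Z_x^*$ of Claim 1.

Now form the balls $a(\gamma_J)+Q_{J,k}(B(0.96))$ in $\cS_i$. By (\ref{redirect}) and (\ref{chain})(a) there is $M_0$ such that, for large $i$, those with $k\ge M_0$ lie within $\delta$ of $\sigma'_J$. So does the $J$th copy of the lead of $\cS_i$. For $k<M_0$ the maps $Q_{J,k}$ are the same as in $\cS$, so the balls of radius $0.92$ lie within $\delta$ of $W$. By Claim 1, the input of $\gamma_J^{-1}$ is outside all these balls. As in Claim 2, the offset of $y$ is less than $1/0.92<1.1$, and less than $1/0.96$ if $k\ge M_0$. This proves Claim 3.

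\claim4 {\em The point $y$ satisfies (I).}

\medskip
Suppose $\lev y\le L_2$. After applying a power of $\kappa$, the point $y$ lies in a fixed compact set. Put $\eta=\delta\mu_1/4$. Let $\mathcal U$ be the set of words $u$ of $\cS$ with $r(u)\ge\eta$ and with $a(u)$ within $4/\mu$ of this compact set. By (\ref{finite}), $\mathcal U$ is finite up to powers of $\kappa$ on the right. Adjoin the empty word.

We read the address of $y$ one syllable at a time. Suppose the part read so far is the word $u_i$ of $\cS_i$ determined by some $u\in\mathcal U$. If the input of $u_i$ is in $\cH$, then $y$ is close to $u(\cH)\subset\hat Z_x$ and we are done. Otherwise $y=u_iT(y')$ for a marked point $y'\in\V_{x'}$. (For the empty word $y'=y$.)

There is $\delta'>0$, the same for all $u\in\mathcal U$ and all large $i$, such that (I) holds for $y$ whenever $y'$ is within spherical distance $\delta'$ of $\hat Z_{x'}\cup\{\infty\}$. This is because $u_i$ converges uniformly to $u$, and $uT$ maps that set into $\hat Z_x$. So we are done in each of the following cases:
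\begin{itemize}
\item $y'\in\C$, or $y'$ is outside a certain bounded set.
\item The first letter of $y'$ has sufficiently small size. Then $y'$ is near $\C$.
\item Neither of these holds, and the first syllable of $y'$ is a forward run that reaches a sufficiently large index or is infinite. It starts at one of finitely many places $\kappa^pa(\gamma_j)$. By (\ref{local})(c), (\ref{chain})(a) and (\ref{redirect}), $y'$ is near $\kappa^p\sigma'_j$.
\end{itemize}
In the remaining case the first syllable of $y'$ comes from one of finitely many words $v$ of $\cS$, up to powers of $\kappa$ on the right. Put $w=uTv$, and let $w_i$ be the corresponding word of $\cS_i$. If $r(w)\ge\eta$ then $w\in\mathcal U$, and we read on. This can happen only boundedly many times.

So suppose $r(w)<\eta$. The input of $w_i$ is in $\cH$, or it crosses a junction which is not a link. We claim that it is at least $\mu_1$ from $b(w_i)$. This is clear for $\cH$. If $\lev b(w_i)\ge L_1+10$ it follows from (\ref{local})(b). Otherwise it follows from (I) for the input and the choice of $\mu_1$, since $b(w_i)$ is close to the marked point $b(w)$ of $\cS$. Therefore
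$$|y-a(w_i)|\le r(w_i)/\mu_1<\delta/2 .$$
Finally $a(w_i)$ is within $\delta/2$ of $a(w)\in\hat Z_x$ for large $i$. Only finitely many words of $\cS$ have been used. This proves Claim 4 and completes the induction.

\claim5 {\em The system $\cS_i$ is good.}

\medskip
All marked points in special pictures are safe, which gives (G1). Claim 3 gives (G2). By (I), condition (G3) holds at levels up to $L_2-10$.

Suppose $Z_x$ and $Z_x^*$ meet at a higher level. By (\ref{local})(b), marked points from the two sides that approach the common point begin with the two letters of one link $\gamma_{k-1}T\gamma_k$, and $k>J$. Work in the picture containing $\sigma_k$, with origin at $a(\gamma_k)$. The points beginning with $\gamma_k$ lie in the compact set
$$Y=\Phi_k^{-1}(\sigma)\cup\bigcup_{k'\ge k}Q_{k,k'}(B(0.8)),$$
formed in $\cS_i$. The points from the other side come from backward runs. Those whose run has least index $j\ge J$ lie in the closed set $Q_{j,k}^{-1}\{|\xi|\ge1.25\}$, which misses $Y$ by (\ref{chain})(b). The others lie in the image of the closed $\delta$-neighborhood of the set $\hat Z_x^*$ of Claim 1. This image misses $Y$, by the proof of Claim 3. There are finitely many of these closed sets, so we have a contradiction. This proves Claim 5, and with it (2).

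\medskip
For (1) there are no exceptional low levels. If every shorter marked point in a special picture is within $1.05$ of $\C$, then the proof of (\ref{local}) applies with no restriction on level. Claim 2 then applies with $J=0$. By induction all marked points in special pictures are within $1.05$ of $\C$, which gives (G1) and (G2). The argument of Claim 5 gives (G3).
\end{proof}

\section{Groups Of The First Kind.}

\begin{proof}[Proof of (\ref{main})]
For a compact set $E\subset V_0$, let $\hat E$ be the union of the closed horoballs of diameter $200$ based at points of $E$. Start with a good system $\cS^0$ given by (\ref{comb})(1). Its set $Z_0$ lies within bounded distance of $\C$. So there is a closed ball $E^0$ of diameter $1$ with $\hat E^0\cap Z_0=\emptyset$.

Let $O_1,O_2,\dots$ be open balls forming a base for $V_0$. We construct good systems $\cS^k$, compact sets $E^0\supset E^1\supset\cdots$, and words $w_k$ at $0$ with letters in $F$, such that:\\
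(1) The volume of $E^k$ is more than half that of $E^0$, and $\hat E^k$ misses the set $Z_0$ of $\cS^k$.\\
(2) In $\cS^k$ we have $a(w_j)\in O_j$ for all $j\le k$.\\
(3) The homomorphism $\phi|F$ does not depend on $k$. From $\cS^{k-1}$ to $\cS^k$ the matrices of $g_0$ and $g_1$ move by less than $2^{-k}$.

Suppose $\cS^{k-1}$ has been constructed. Apply (\ref{route}) to $O_k$. The compact set $E^{k-1}\cap\hat Z_0$ has measure zero. Remove a small open neighborhood of it from $E^{k-1}$ to obtain $E^k$. Then $\hat E^k$ misses $\hat Z_0$.

Choose the new apex $z'$ in the translate of $O_k$ where $\alpha'$ ends, and redirect. By (\ref{comb})(2), for large $M$ the new system is good and satisfies (1). The finitely many arcs which carry $z'$ into $O_k$ join the same pictures as before. The points of tangency of the new chain converge to $z'$. So there is a word $w_k$ at $0$ with $a(w_k)\in O_k$.

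The letters of $w_k$ are products of finitely many of the $g_j$. They therefore lie in $F$ once finitely many more cusps have been filled. Fill these one at a time. By (\ref{comb})(2), if the coefficients are large then the systems remain good and (1), (2), (3) hold. This gives $\cS^k$.

\medskip
By (3) the representations of $F$ converge. The hops are fixed, so the representations of the finitely generated free group $K$ converge too. Consider the limit representation, and put $E=\bigcap E^k$. This compact set has positive measure.

Let $g\in K\setminus\kk$ and $\xi\in E$. In $\cS^k$ the horoball $g^{-1}(\cH)$ is based at $b(g)$, has diameter $r(g)/100$, and consists of marked points. By (1) it misses the horoball of diameter $200$ at $\xi$. This says that $|\xi-b(g)|^2>2r(g)$, so $|g'(\xi)|<1/2$. In the limit,
$$|g'(\xi)|\le1/2\qquad\mbox{for all }g\in K\setminus\kk\mbox{ and }\xi\in E .$$
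So the elements outside $\kk$ stay away from the identity, while $\kappa$ is a translation of length $4$. Hence the representation is faithful and discrete.

If $\xi$ and $g\xi$ were both in $E$ for some $g\notin\kk$, the inequality for $g$ and $g^{-1}$ would contradict the chain rule. The translates of $E$ by $\kk$ are disjoint because $E$ has diameter at most $1$. This proves (b).

By (2), in the limit $w_k(\infty)$ lies in the closure of $O_k$. It is the fixed point of the parabolic element $w_k\kappa w_k^{-1}$ of $K$. So the limit set is dense, which proves (a).
\end{proof}

\end{document}
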